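\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\metr}{\mathbf{g}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\LARGE\bf Sub-Riemannian structures with bounded\\[2mm] invariants on 3D manifolds}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that uniform bounds on the two basic invariants $\chi$ and $\kappa$ control a three dimensional contact sub-Riemannian structure, as bounds on the sectional curvature control a Riemannian one. No assumption is made on derivatives of the invariants, on the volume or on an injectivity radius. We deduce that a closed 3-manifold collapses with bounded invariants if and only if it is a graph manifold, that an almost flat structure is contactomorphic to a quotient of the Heisenberg group, and that under a diameter bound all but finitely many contact structures have a continuous local symmetry.
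\end{abstract}

{\bf MSC classes}: 53C17 $\cdot$ 53C23 $\cdot$ 57K33

\medskip
{\bf Keywords}: sub-Riemannian geometry, contact structures, collapsing, finiteness theorems.

\section{Introduction}

Throughout the paper $(M,\Delta,\metr)$ is a smooth connected 3-manifold with a cooriented contact distribution $\Delta$ and a smooth metric $\metr$ on $\Delta$. The contact form $\omega$ is normalized so that $d\omega|_\Delta$ is an area form of $\metr$, and $f_0$ is its Reeb field. Diameter and completeness refer to the Carnot--Carath\'eodory distance $d$, and $\Vol(M)=\int_M\omega\wedge d\omega$. We write $\bar\metr$ for the Riemannian extension of $\metr$ in which $f_0$ is a unit normal to $\Delta$.

Such a structure has two basic invariants, the functions $\chi\ge0$ and $\kappa$ of \cite{agrexp}. Up to constant factors they are the norm of the torsion and the curvature of the Tanaka--Webster connection. Agrachev and Barilari \cite{AB} used them to classify left-invariant structures on Lie groups (see also \cite{FG}). In particular $\chi=\kappa=0$ characterizes, locally, the Heisenberg group
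$$H_3=\R^3,\qquad \omega_H=dt+x\,dy,\qquad \metr_H=dx^2+dy^2 .$$

These results concern constant invariants. If $\chi$ and $\kappa$ are to play the role of curvature, they should also govern the geometry and the topology when they are merely bounded. In Riemannian geometry this is the content of the finiteness, almost flatness and collapsing theorems of Cheeger, Gromov and Fukaya \cite{cheeger,almostflat,CG,CFG}. We prove their sub-Riemannian counterparts in terms of the single quantity
$$\Lambda=\sup_M\,(\chi+|\kappa|).$$

The Riemannian theorems cannot be applied to $\bar\metr$. Its curvature contains derivatives of the torsion and is not bounded in terms of $\Lambda$ (Remark \ref{r:unbounded}). Such derivatives also enter the sub-Riemannian Jacobi equation, so the usual comparison arguments along geodesics are not available either.

\medskip
\emph{Remark.}
Comparison theorems based on the curvature of the geodesic flow are proved in \cite{AL}. Estimates on the size of standard neighborhoods are given in \cite{EKM} in terms of Riemannian curvature, and in \cite{ABBR} by means of sub-Riemannian Jacobi curves. The closest convergence results are those of Chang, Dong and Ren \cite{CDR}. They treat noncollapsed sequences, under hypotheses that involve derivatives of the torsion or an Einstein-type equation.
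\medskip

Our first result says that $\Lambda$ alone fixes the scale below which the structure looks like $H_3$. Set $Q_r=\{|x|<r,\ |y|<r,\ |t|<r^2\}\subset H_3$.

\begin{theorem}\label{t:local}
For every $\delta>0$ there are constants $r>0$ and $C_0,C_1,\dots$ with the following properties. Let $(M,\Delta,\metr)$ be complete, with $\Lambda\le1$.
\begin{itemize}
\item[$(i)$] For every $q\in M$ there is a local diffeomorphism $\Phi:Q_r\to M$ such that
$$\Phi(0)=q,\qquad \Phi^*\omega=\omega_H,\qquad e^{-\delta}\metr_H\le\Phi^*\metr\le e^{\delta}\metr_H .$$
\item[$(ii)$] If $M$ is closed, it carries a Riemannian metric $g'$ with $e^{-\delta}\bar\metr\le g'\le e^{\delta}\bar\metr$ whose curvature tensor satisfies $|\nabla^k\mathrm{Rm}|\le C_k$ for all $k\ge0$.
\end{itemize}
\end{theorem}

The map $\Phi$ need not be injective. This is unavoidable, since $M$ may be arbitrarily collapsed, and it is what allows us to describe collapsing. Recall that a closed orientable 3-manifold is a \emph{graph manifold} if it is obtained by gluing products $\Sigma\times S^1$ along their boundary tori, the $\Sigma$ being compact orientable surfaces with boundary. The product $\Lambda^2\Vol(M)$ is invariant under dilations of the metric.

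\begin{theorem}\label{t:volume}
Let $M$ be a closed orientable 3-manifold, and let $v(M)$ be the infimum of $\Lambda^2\Vol(M)$ over all contact sub-Riemannian structures on $M$. Then $v(M)=0$ if and only if $M$ is a graph manifold. Otherwise
$$v(M)\ge \eps_0\max\{1,\|M\|\},$$
where $\|M\|$ is the simplicial volume and $\eps_0>0$ is a universal constant.
\end{theorem}

Under a diameter bound we also control the contact structure. We say that a closed contact manifold $(M,\Delta)$ has a \emph{nilpotent symmetry} if a connected nilpotent Lie group acts on its universal cover in such a way that
\begin{itemize}
\item[-] the action is normalized by the deck transformations;
\item[-] it preserves the lifts of a contact form for $\Delta$ and of a Riemannian metric;
\item[-] its orbits project onto compact submanifolds of $M$ of positive dimension.
\end{itemize}
According to the dimension of the generic orbit, this covers forms invariant along a Seifert fibration (cf.\ \cite{lutz}), forms locally invariant under a 2-torus, and quotients of $H_3$.

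\begin{theorem}\label{t:diam}
For closed contact sub-Riemannian 3-manifolds the following holds.
\begin{itemize}
\item[$(i)$] There is a universal $\eps_1>0$ such that, if $\Lambda\diam(M)^2\le\eps_1$, then $(M,\Delta)$ is contactomorphic to a quotient of $H_3$ by a discrete group of isometries.
\item[$(ii)$] For all $D,v>0$, the structures with $\Lambda\le1$, $\diam(M)\le D$ and $\Vol(M)\ge v$ fall into finitely many contactomorphism classes.
\item[$(iii)$] For all $D>0$, the structures with $\Lambda\le1$ and $\diam(M)\le D$ such that $(M,\Delta)$ has no nilpotent symmetry fall into finitely many contactomorphism classes.
\end{itemize}
\end{theorem}

Both invariants are needed. The classification of \cite{AB} contains a structure with $\chi=0$ on $SU(2)$ and one with $\kappa=0$ on the compact quotients of $SL(2)$, so $(i)$ fails if either term is removed from $\Lambda$. Our constants come from compactness arguments and are not explicit. When the diameter is unbounded we determine the topology of a collapsed manifold, but not its contact structure.

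The proof of Theorem \ref{t:local} follows Anderson's blow-up scheme for the harmonic radius \cite{anderson}, with immersed charts as in Petersen, Wei and Ye \cite{PWY}. The main point is that the frame defined by the gradient of a harmonic function satisfies equations in which no derivative of the torsion has to be estimated. Along a blow-up sequence this produces almost parallel frames. We continue them to large boxes and then recover an exact Darboux chart from a well chosen surface transverse to $f_0$. Theorems \ref{t:volume} and \ref{t:diam} also use the Riemannian theory, together with a smoothing of $\omega$ through contact forms.

\section{Basic definitions}

A \emph{frame} is a local orthonormal frame $f_1,f_2$ of $\Delta$ with $d\omega(f_1,f_2)=1$. Its commutators have the form
\begin{align}\label{eq:comm}
[f_1,f_0]&=A_1f_1+(A_2+c)f_2,\notag\\
[f_2,f_0]&=(A_2-c)f_1-A_1f_2,\\
[f_2,f_1]&=af_1+bf_2+f_0.\notag
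\end{align}
With $A=A_1+iA_2$, the invariants are \cite{AB}
$$\chi=|A|,\qquad \kappa=f_2a-f_1b-a^2-b^2+c .$$
Multiplying distances by $\lambda$ multiplies $\omega$ by $\lambda^2$ and the invariants by $\lambda^{-2}$.

Let $\nu_0=\omega,\nu_1,\nu_2$ be the dual coframe, and put
$$\theta=\nu_1+i\nu_2,\qquad \eta=a\nu_1+b\nu_2-c\nu_0,\qquad W=af_1+bf_2 .$$
Then \eqref{eq:comm} gives
\begin{equation}\label{eq:structure}
d\nu_0=\nu_1\wedge\nu_2,\qquad d\theta=-i\eta\wedge\theta+A\,\nu_0\wedge\bar\theta,\qquad d\eta(f_1,f_2)=-\kappa .
\end{equation}
A rotation $\theta\mapsto e^{i\psi}\theta$ of the frame replaces $\eta$ by $\eta-d\psi$. The Lie derivative of $\theta$ along $f_0$ is $ic\theta+A\bar\theta$. Hence in time $t$ the Reeb flow distorts $\nu_1^2+\nu_2^2$ by a factor at most $e^{2\Lambda|t|}$.

Divergences are taken with respect to $\omega\wedge d\omega$, so that $\dv f_1=b$ and $\dv f_2=-a$. For a function $u$ we set $\nabla u=(f_1u)f_1+(f_2u)f_2$ and $Lu=\dv\nabla u$. We call $u$ \emph{harmonic} if $Lu=0$. Weak solutions are smooth by H\"ormander's theorem.

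On $H_3$ the product is $(x,y,t)(x',y',t')=(x+x',y+y',t+t'-xy')$, the left-invariant frame is $X_1=\partial_x$, $X_2=\partial_y-x\partial_t$, and $z=x+iy$.

\begin{definition}
A \emph{$\delta$-chart of size $r$} centered at $q$ is a map $\Phi:Q_r\to M$ as in Theorem \ref{t:local}$(i)$, together with a frame on $Q_r$ for the pulled back structure such that $r^{1/2}\|W\|_{L^8(Q_r)}\le\delta$.
\end{definition}

This notion is compatible with dilations and with restriction to smaller boxes. We always pull the structure back to $Q_r$. There $f_0=\partial_t$, the volume is the Lebesgue measure, and
\begin{equation}\label{eq:G}
Lu=X_i(G^{ij}X_ju),\qquad |G-I|\le C\delta,\qquad |\partial_tG|\le C\chi .
\end{equation}

From now on $\delta\le\delta_0$, where $\delta_0\le 1$ is a small universal constant. Constants $C$ may depend on the boxes and exponents involved, but not on $\delta$ or on the structure. We use the Sobolev inequalities of $H_3$ \cite{folland}. Locally, an $L^s$ bound on $u$ and $\nabla u$ bounds $u$ in $L^{4s/(4-s)}$ if $1<s<4$, and in a H\"older space if $s>4$.

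\begin{lemma}\label{l:Lp}
Let $2\le s\le8$ and $0<r<r'\le1$. In a $\delta$-chart of size $1$, let $u$ be a smooth solution of $Lu=\dv F+f$ on $Q_{r'}$, with $F$ horizontal. Then
$$\|u\|_{L^s(Q_r)}+\|\nabla u\|_{L^s(Q_r)}\le C\big(\|u\|_{L^2}+\|F\|_{L^s}+\|f\|_{L^{4s/(4+s)}}\big),$$
where the norms on the right are taken on $Q_{r'}$.
\end{lemma}

\begin{proof}
For $G=I$ and compactly supported $u$, the estimate
$$\|\nabla u\|_{L^s}\le C(\|F\|_{L^s}+\|f\|_{L^{4s/(4+s)}})$$
follows from the singular and fractional integral bounds of \cite{folland}. It persists for small $\delta_0$, because the term $(G-I)\nabla u$ can be absorbed. For a cutoff function $\varphi$ we have
$$L(\varphi u)=\dv(\varphi F+u\nabla\varphi)+\varphi f+(\nabla u-F)\cdot\nabla\varphi .$$
The Caccioppoli and Sobolev inequalities bound $\nabla u$ in $L^2_{loc}$ and $u$ in $L^4_{loc}$. This gives the lemma for $s\le4$. If $s>4$, the case $s=4$ bounds $\nabla u$ in $L^4_{loc}$ and $u$ in $L^8_{loc}$, and we apply the estimate once more.
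\end{proof}

We also need the Poincar\'e lemma with gain of one derivative \cite{CM}, in Euclidean Sobolev spaces.
\begin{itemize}
\item[(P)] On a bounded convex domain, a smooth closed form has a smooth primitive whose $W^{k+1,8}$ norm is bounded by a constant times the $W^{k,8}$ norm of the form, for $k=-1,0$.
\end{itemize}

\section{Harmonic functions}

For a function $u$ we write
$$w=f_0u,\qquad \sigma=Zu,\qquad\text{where } Z=f_1+if_2 .$$
Let $D_j=f_j+i\eta(f_j)$ for $j=0,1,2$, and $D\sigma=\nabla\sigma+i\sigma W$. The last identity in the next lemma is a form of Greenleaf's Bochner formula \cite{greenleaf}.

\begin{lemma}\label{l:bochner}
If $u$ is harmonic, then
\begin{align}
(D_1-iD_2)\sigma&=-iw,\label{eq:b1}\\
D_0\sigma&=Zw-A\bar\sigma,\label{eq:b2}\\
\dv D\sigma+iW\cdot D\sigma&=-2iZw+iA\bar\sigma+\kappa\sigma .\label{eq:b3}
\end{align}
\end{lemma}

\begin{proof}
The last line of \eqref{eq:comm} gives $(D_1-iD_2)\sigma=Lu-if_0u$, and the first two lines give \eqref{eq:b2}. The left side of \eqref{eq:b3} is $\square\sigma$, where $\square=D_1^2+D_2^2+bD_1-aD_2$. By \eqref{eq:comm} and \eqref{eq:structure},
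$$[D_1,D_2]=-aD_1-bD_2-D_0-i\kappa .$$
Since $Z=D_1+iD_2+b-ia$, it follows that $Z(D_1-iD_2)=\square+iD_0-\kappa$. Apply this to $\sigma$ and use \eqref{eq:b1} and \eqref{eq:b2}.
\end{proof}

\begin{proposition}\label{p:harm}
There is $\gamma\in(0,1)$ with the following property. Consider a $\delta$-chart of size $1$ of a structure with $\Lambda\le1$, and let $u$ be harmonic on $Q_1$ with $\|u\|_{L^2(Q_1)}\le1$. Then
\begin{gather*}
\|\sigma\|_{C^\gamma(Q_{3/4})}+\|w\|_{C^\gamma(Q_{3/4})}\le C,\\
\|\nabla w\|_{L^8(Q_{1/2})}\le C\big(\|w\|_{L^2(Q_{3/4})}+\Lambda\big).
\end{gather*}
\end{proposition}

\begin{proof}
All bounds are local in $Q_1$. By Lemma \ref{l:Lp}, $|\sigma|=|\nabla u|$ is bounded in $L^8$. Differentiating $Lu=0$ in $t$ we get
\begin{equation}\label{eq:w}
Lw=\dv F,\qquad |F|\le C\Lambda|\nabla u| .
\end{equation}
Let $\varphi$ be a cutoff function and $I=\int\varphi^2|D\sigma|^2$. By \eqref{eq:b1} we have $w^2\le2|D\sigma|^2$. Testing \eqref{eq:w} with $\varphi^4w$ therefore gives $\int\varphi^4|\nabla w|^2\le C(I+1)$. Testing \eqref{eq:b3} with $\varphi^2\bar\sigma$ gives
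$$I\le C\int\varphi^2|\sigma||\nabla w|+C\le C(I+1)^{1/2}.$$
So $D\sigma$ and $w$ are bounded in $L^2$. Lemma \ref{l:Lp} applied to \eqref{eq:w} now bounds $w$ and $\nabla w$ in $L^8$, and proves both statements about $w$.

Equation \eqref{eq:b3} can be written as
$$L\sigma=-\dv(i\sigma W)-iW\cdot D\sigma+f,$$
with $f$ and $W$ bounded in $L^8$. We apply Lemma \ref{l:Lp} three times. First, $\sigma W\in L^4$ and $W\cdot D\sigma\in L^{8/5}$, so $\nabla\sigma\in L^{8/3}$. Then $W\cdot D\sigma\in L^2$, so $\nabla\sigma\in L^4$ and $\sigma\in L^{24}$. Finally $\sigma W\in L^6$ and $W\cdot D\sigma\in L^{8/3}$, so $\nabla\sigma\in L^6$. This bounds $\sigma$ in a H\"older space.
\end{proof}

On a Riemannian surface, the Laplacian of $\log|\nabla u|$ equals the Gaussian curvature when $u$ is harmonic. Here is the analogous statement.

\begin{lemma}\label{l:log}
Let $u$ be harmonic with $\nabla u\ne0$, and set $h=\log|\nabla u|$. In the frame with $f_1=e^{-h}\nabla u$ we have
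\begin{gather}
a=f_2h-e^{-h}w,\qquad b=-f_1h,\qquad f_0h-ic=e^{-h}Zw-A,\label{eq:abc}\\
Lh=\kappa-c+\dv(e^{-h}wf_2).\label{eq:h}
\end{gather}
\end{lemma}

\begin{proof}
In this frame $\sigma=e^h$, so \eqref{eq:abc} restates \eqref{eq:b1} and \eqref{eq:b2}. Thus $\nabla h=af_2-bf_1+e^{-h}wf_2$, while $\dv(af_2-bf_1)=\kappa-c$ by the definition of $\kappa$.
\end{proof}

\section{Almost parallel frames}\label{s:flat}

In this section $M_n$ is a sequence of structures with $\Lambda(M_n)\to0$. Statements are meant for large $n$, limits are taken as $n\to\infty$, and we often omit the index.

\begin{definition}
Let $U\subset H_3$ be open. A \emph{flat sequence} on $U$ is a sequence of local diffeomorphisms $\Phi_n:U\to M_n$, with frames on $U$ for the pulled back structures, such that $\nu_0\to\omega_H$ and $\theta\to dz$ locally uniformly, and $\eta\to0$ in $L^8_{loc}(U)$.
\end{definition}

These maps are not required to be contact, which makes it possible to glue them.

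\begin{proposition}\label{p:flat}
Let $q_n\in M_n$ be centers of $\delta$-charts of size $1$, and let $e_n\in\Delta_{q_n}$ be unit vectors. On a universal neighborhood of $0\in H_3$ there is a flat sequence sending $(0,f_1)$ to $(q_n,e_n)$.
\end{proposition}

\begin{proof}
We work in the given charts.

\emph{Step 1: a harmonic function without critical points.}
By \eqref{eq:G}, $G$ differs from $\bar G(x,y)=G(x,y,0)$ by $o(1)$ uniformly. Let $v(x,y)$ solve $\partial_i(\bar G^{ij}\partial_jv)=0$ on the square $(-1,1)^2$ with boundary values $x$. Let $u$ be the variational solution of $Lu=0$ on $Q_1$ with boundary values $v$. The energy estimate and the Friedrichs inequality along $X_1$ give
$$\|\nabla(v-x)\|_{L^2}\le C\delta,\qquad \|u-v\|_{L^2}+\|\nabla(u-v)\|_{L^2}\to0 .$$
So $w=\partial_t(u-v)$ tends to $0$ as a distribution. By Proposition \ref{p:harm}, $w\to0$ uniformly on $Q_{3/4}$ and $\nabla w\to0$ in $L^8(Q_{1/2})$. The function $|\nabla u|$ has bounded H\"older norm on $Q_{3/4}$ and lies within $C\delta+o(1)$ of $1$ in $L^2$. Hence $\frac12\le|\nabla u|\le2$ on $Q_{1/2}$, provided $\delta_0$ is small.

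\emph{Step 2: the form $\eta$ is almost independent of $t$.}
On $Q_{1/2}$ take the frame of Lemma \ref{l:log}. By \eqref{eq:abc},
\begin{equation}\label{eq:eta}
c\to0,\qquad \partial_th\to0,\qquad \eta+\iota_{\nabla h}(dx\wedge dy)\to0\qquad\text{in }L^8(Q_{1/2}).
\end{equation}
By \eqref{eq:h}, $Lh=\dv F+f$ with $F,f\to0$ in $L^8$. In particular $\nabla h$ is bounded in $L^8(Q_{1/3})$.

For $|s|\le1/32$ let $h_s(x,y,t)=h(x,y,t+s)$. Translations in $t$ commute with $X_1,X_2$ and change $G$ by $o(1)$. So on $Q_{1/4}$ the function $h_s-h$ satisfies an equation of the same type, again with $F,f\to0$ in $L^8$. It tends to $0$ in $L^2$ by \eqref{eq:eta}. Lemma \ref{l:Lp} gives $\nabla(h_s-h)\to0$ in $L^8(Q_{1/8})$, uniformly in $s$.

Let $\bar\eta$ be the 1-form in $(x,y)$ obtained by averaging the coefficients of $dx$ and $dy$ in $\eta$ over $|t|<1/64$. The last estimate and \eqref{eq:eta} show that
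$$\eta-\bar\eta\to0\qquad\text{in }L^8(Q_{1/8}).$$

\emph{Step 3: rotation of the frame.}
Since $X_1\wedge X_2=f_1\wedge f_2$, equation \eqref{eq:structure} gives
$$d\bar\eta(\partial_x,\partial_y)=-\kappa-d(\eta-\bar\eta)(X_1,X_2).$$
Integrating against a fixed bump function of $t$, we see that $d\bar\eta\to0$ in $W^{-1,8}$ of the square. By (P) there are smooth functions $\psi(x,y)$ with $\bar\eta-d\psi\to0$ in $L^8$. After rotating the frame by $\psi$ we have $\eta\to0$ in $L^8(Q_{1/8})$.

\emph{Step 4: coordinates.}
Now $d\theta\to0$ in $L^8$ by \eqref{eq:structure}. Since $W^{1,8}\subset C^0$, (P) gives functions $x',y'$ vanishing at $0$ with $\theta-d(x'+iy')\to0$ uniformly. Then $d(\nu_0-x'dy')\to0$ uniformly. So there is $t'$ vanishing at $0$ with $\nu_0-x'dy'-dt'\to0$ uniformly.

The differential of the map $(x',y',t')$ is bounded and has bounded inverse. By lifting segments, this map has a smooth local inverse on a ball of universal radius about $0$. Composing it with the chart gives a flat sequence. To prescribe $f_1$ at the origin, we precompose with the automorphism of $H_3$ that covers a suitable rotation of the $z$-plane, and rotate the frame by the opposite constant angle.
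\end{proof}

\begin{proposition}\label{p:extend}
Let $q_n\in M_n$. Assume that for every $R$ and all large $n$, each point at $\bar\metr$-distance at most $R$ from $q_n$ is the center of a $\delta$-chart of size $1$. Then on every box $Q_R$ there is a flat sequence with $\Phi_n(0)=q_n$.
\end{proposition}

\begin{proof}
Call a box $B=\{|x|<r_1,|y|<r_2,|t|<r_3\}$ \emph{admissible} if, for all points $q_n'$ at bounded $\bar\metr$-distance from $q_n$ and all unit vectors $e_n\in\Delta_{q_n'}$, some flat sequence on $B$ sends $(0,f_1)$ to $(q_n',e_n)$. Small boxes are admissible by Proposition \ref{p:flat}.

Let $B$ be admissible, let $\Phi_n$ be such a sequence, and let $p\in B$. Apply admissibility at $\Phi_n(p)$ and translate by $p$. This gives a flat sequence $\Psi_n$ on $pB$ that has the same image point and the same image frame as $\Phi_n$ at $p$. The set $B\cap pB$ is convex.

We claim that on its compact convex subsets containing $p$ there are maps $\tau_n$ with $\Psi_n\circ\tau_n=\Phi_n$ and $\tau_n(p)=p$, and that they satisfy
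\begin{equation}\label{eq:tau}
\tau_n\to\mathrm{id}\ \text{ in }C^1,\qquad \tau_n^*\theta^\Psi=e^{i\psi_n}\theta^\Phi,\qquad \psi_n\to0\ \text{ in }W^{1,8}.
\end{equation}
A local lift $\tau_n$ preserves $\nu_0$ and multiplies $\theta$ by some $e^{i\psi_n}$. So its differential is bounded, with bounded inverse. Suppose $\tau_n(p')\to p'$ and $\psi_n(p')\to0$ at a point $p'$, as is the case at $p$. Then $\tau_n$ is defined and injective on a ball about $p'$, whose radius is uniform for $p'$ in a compact set. On this ball $d\psi_n=\eta^\Phi-\tau_n^*\eta^\Psi\to0$ in $L^8$, so $\psi_n\to0$ uniformly. Any limit of the $\tau_n$ fixes $p'$ and preserves the coframe $(\omega_H,dz)$, so it is the identity. The differentials converge uniformly because the coframes do. Continuing along segments in finitely many steps proves the claim.

Let $0\le\ell\le1$ be a fixed smooth function and $T_n=(1-\ell)\tau_n+\ell\,\mathrm{id}$. By \eqref{eq:tau}, the maps $\Psi_n\circ T_n$, with the frames given by $e^{-i(1-\ell)\psi_n}T_n^*\theta^\Psi$, form a flat sequence. It coincides with $\Phi_n$ where $\ell\equiv0$ and with $\Psi_n$ where $\ell\equiv1$.

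Use this with $p=(0,\pm r_2/2,0)$, and with $\ell$ a function of $y$ that passes from $0$ to $1$ in $r_2/4<\pm y<r_2/2$. We find that every box relatively compact in the box with sides $(r_1,3r_2/2,r_3)$ is admissible. The same argument applies to $t$. By iteration, $r_2$ and $r_3$ can be made arbitrarily large with an arbitrarily small loss in $r_1$. The choice $p=(\pm r_1/2,0,0)$ then shows that every box with first side less than $3r_1/2$ is admissible. Iterating again, all boxes are admissible.
\end{proof}

\begin{proposition}\label{p:darboux}
If there is a flat sequence $\Phi_n$ on $Q_{100}$, then for large $n$ the point $\Phi_n(0)$ is the center of a $\delta$-chart of size $5$.
\end{proposition}

\begin{proof}
By \eqref{eq:structure}, $d\theta\to0$ in $L^8_{loc}$. By Fubini's theorem there are $t_n\in(-1,1)$ such that the restriction $\beta$ of $\theta$ to the disc $\Sigma=\{|z|<50,\ t=t_n\}$ satisfies
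$$\beta\to dz\ \text{ uniformly},\qquad d\beta=k\,d\bar z\wedge dz,\quad k\to0\ \text{ in }L^8(\Sigma).$$

The form $\beta$ is a multiple of $dz+\mu\,d\bar z$, with $\mu\to0$ uniformly. Cut off $\mu$ outside $|z|\le40$ and let $\zeta$ be the principal solution of the Beltrami equation \cite{AhB}. It is a smooth diffeomorphism of the plane, $\zeta\to z$ uniformly, and the differential of its inverse tends to the identity in $L^s_{loc}$ for every finite $s$. On $|\zeta|<30$ we can therefore write $\beta=E\,d\zeta$, with $E\to1$ in $L^4$. If $J$ is the Jacobian of $z$ with respect to $\zeta$, then $\partial_{\bar\zeta}E=kJ$, and
$$\int|kJ|^4\,d^2\zeta\le\Big(\int|k|^8\,d^2z\Big)^{1/2}\Big(\int J^7\,d^2\zeta\Big)^{1/2}\to0 .$$
Hence $E\to1$ in $W^{1,4}$, and so in $C^{1/2}$, on $|\zeta|\le20$.

We now correct the area form, in the spirit of \cite{DM}. By the inverse function theorem, the equation $\det(I+\mathrm{Hess}\,\phi)=|E|^2$ on this disc, with zero boundary values, has solutions $\phi\to0$ in $C^{2,1/2}$. They are smooth in the interior by Schauder theory. Let $x',y'$ be the components of $\zeta+\operatorname{grad}\phi$. Then
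$$dx'\wedge dy'=d\omega|_\Sigma,\qquad d(x'+iy')-\beta\to0\ \text{ uniformly}.$$

Since $f_0\to\partial_t$ locally uniformly, the Reeb orbit of the origin meets $\Sigma$ at a point whose $z$-coordinate tends to $0$. Add constants to $x',y'$ so that they vanish there, and let $j(x',y')\in\Sigma$ be the inverse map. The form $x'dy'-j^*\omega$ is closed, hence equal to some $dS$, and it tends to $0$ uniformly. Define on $Q_5$
$$\Theta(x',y',t')=e^{(t'+S(x',y'))f_0}\big(j(x',y')\big),$$
with the constant in $S$ chosen so that $\Theta(0)=0$.

Then $\Theta^*\omega=dt'+x'dy'$, and $\Theta$ tends uniformly to the inclusion. It is injective, because $t$ increases along Reeb orbits. Since $\theta(f_0)=0$ and the distortion of the Reeb flow tends to $1$, we have $\Theta^*\metr\to\metr_H$ uniformly. Finally $\Theta$ preserves the contact volume, so the pulled back frame has $\|W\|_{L^8(Q_5)}\to0$. Thus $\Phi_n\circ\Theta$ is the required chart.
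\end{proof}

\section{Proof of Theorem \ref{t:local}}

\subsection{Uniform Darboux charts}

Fix $\delta\le\delta_0$, and let $r(q)\in(0,\infty]$ be the supremum of the sizes of $\delta$-charts centered at $q$. This function is locally bounded away from zero. Indeed, take a Darboux chart for $\omega$ in which $\metr=\metr_H$ at the origin, and compose it with small left translations.

Suppose that there are complete $M_n$ with $\Lambda\le1$ and points $q_n$ with $r(q_n)\to0$. We may assume that $r\ge r(q_n)/2$ on the ball of radius $n\,r(q_n)$ about $q_n$. If this fails at some point, we replace $q_n$ by that point and repeat. The process stops, since otherwise it would produce a Cauchy sequence along which $r\to0$.

Dilate $M_n$ so that $r(q_n)=4$. Then $\Lambda(M_n)\to0$, and every point within distance $4n$ of $q_n$ is the center of a $\delta$-chart of size $1$. Lifting curves to such a chart shows that a $\bar\metr$-ball of universal radius about its center lies in a $d$-ball of universal radius. So the hypothesis of Proposition \ref{p:extend} holds. Propositions \ref{p:extend} and \ref{p:darboux} give $r(q_n)\ge5$, a contradiction. This proves $(i)$, and shows that the maps in $(i)$ can be taken to be $\delta$-charts.

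\subsection{Smoothing of the Riemannian extension}

Fix a small universal $\delta'$. Take a $\delta'$-chart of uniform size $r\le1$ centered at $q$, and dilate it to size $1$. The coordinates $(x^1,x^2,x^3)=(x,y,t)$ are annihilated by $X_1^2+X_2^2$. So the harmonic functions $u^j$ with the same boundary values satisfy
$$\|u^j-x^j\|_{L^2}+\|\nabla(u^j-x^j)\|_{L^2}\le C\delta' .$$
By Proposition \ref{p:harm}, the functions $w^j=f_0u^j$ and $\Gamma^{jk}=\nabla u^j\cdot\nabla u^k=\operatorname{Re}(\sigma^j\bar\sigma^k)$ are bounded in $C^\gamma(Q_{3/4})$. As distributions they are $C\delta'$-close to their values for $x^j$ on $H_3$. Hence they are uniformly close to these values on $Q_{1/2}$ when $\delta'$ is small.

For the original metric we have
$$\bar\metr(du^j,du^k)=r^{-2}\Gamma^{jk}+r^{-4}w^jw^k .$$
This matrix is therefore positive definite and H\"older continuous, with universal bounds. It follows that $(u^1,u^2,u^3)$ has a Lipschitz local inverse on a ball of universal radius. We obtain an immersed chart at $q$ in which the coefficients of $\bar\metr$ are uniformly elliptic and bounded in $C^\gamma$.

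Normalize the coefficients to be $\delta_{jk}$ at the center. On the ball of radius $s$, solve the Dirichlet problem for the Laplacian of $\bar\metr$ with the coordinates as boundary values. Schauder estimates for equations in divergence form give, at every small scale $s$, immersed harmonic charts in which
$$\sup|\bar\metr_{jk}-\delta_{jk}|+s^\gamma[\bar\metr_{jk}]_\gamma\le Cs^\gamma .$$
That is, the weak harmonic $C^{0,\gamma}$ norm of $\bar\metr$ on scale $s$ is at most $Cs^\gamma$.

By \cite[Theorem 1.1]{PWY}, a complete metric with such a bound is $e^{\delta/2}$-equivalent to a metric whose curvature is bounded in terms of $C,\gamma,\delta$. On a closed manifold the latter is $e^{\delta/2}$-equivalent to a metric with uniform bounds on all derivatives of the curvature \cite{BMR}. This proves $(ii)$. \qed

\section{Proof of Theorem \ref{t:volume}}

Suppose $\Lambda\le1$, and let $g'$ be given by Theorem \ref{t:local}$(ii)$ with $\delta=1$. Its curvature is universally bounded, and its volume is comparable to $\Vol(M)$, which is the volume of $\bar\metr$. A closed orientable 3-manifold with bounded curvature and sufficiently small volume is a graph manifold \cite{CG}. Under a curvature bound, the volume also bounds a multiple of $\|M\|$ \cite{gromovvol}. After a dilation, this gives the stated lower bound on $v(M)$ when $M$ is not a graph manifold.

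Conversely, let $M$ be an oriented graph manifold. We may assume that the gluing maps are linear. On each $\Sigma$ choose a metric equal to $dx^2+dy^2$ near the boundary, where $y$ runs along the boundary circles. Choose a primitive $\beta$ of the area form that equals $(x+\mathrm{const})\,dy$ near each of these circles. On $\Sigma\times S^1$ take
$$\omega=\eps\,d\varphi+\beta ,$$
with the metric pulled back from $\Sigma$ and with $S^1$ oriented so that $\omega\wedge d\omega>0$. Here $\chi=0$, the function $\kappa$ does not depend on $\eps$, and the volume is $O(\eps)$.

We join the pieces by necks $I\times T^2$. Let $V$ be the plane of constant 1-forms on $T^2$. A curve $\lambda:I\to V$ with $\lambda\wedge\lambda'\ne0$ defines a structure with coframe
$$\nu_0=\lambda(x),\qquad \nu_1=dx,\qquad \nu_2=\lambda'(x).$$
Write $\lambda''=b\lambda'-m\lambda$. Then $d\nu_2=b\,\nu_1\wedge\nu_2+m\,\nu_0\wedge\nu_1$, and therefore
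\begin{equation}\label{eq:neck}
\chi=\frac{|m|}2,\qquad \kappa=\frac m2-b'-b^2 .
\end{equation}
The collars of the pieces are of this form with $b=m=0$.

At a gluing torus, let $x$ increase in the same direction on both sides. The two collars give two bases $(\lambda,\lambda')$ of $V$ with the same orientation. Their vectors are bounded, and their determinants are fixed multiples of $\eps$. So the transition matrix has fixed positive determinant and norm $O(1/\eps)$. It is thus the product of a fixed scalar matrix and of $O(|\log\eps|)$ matrices from a fixed compact subset of $SL(2)$.

Any two equally oriented bases are joined by a curve with $\lambda\wedge\lambda'\neq0$ that is affine near its ends. To see this, interpolate the radius and the monotone angle in polar coordinates, adding full turns if necessary. The functions $b,m$ are invariant under linear maps of $V$, and the condition $\lambda\wedge\lambda'\neq0$ is open. So, for transition matrices in a compact set, the length of $I$ and the functions $b,b',m$ can be bounded uniformly.

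Concatenate one such curve for each factor. We get a neck of length $O(|\log\eps|)$ on which $\lambda\wedge\lambda'=O(\eps)$, and on which the invariants \eqref{eq:neck} are bounded independently of $\eps$. The resulting structures on $M$ have $\Lambda=O(1)$ and $\Vol(M)=O(\eps|\log\eps|)$. Hence $v(M)=0$. \qed

\begin{remark}\label{r:unbounded}
For constant $b,m$ the necks are locally left-invariant structures on solvable groups from the list in \cite{AB}. For $b=0$ and $|m|\le1$ we have $\Lambda\le1$. On the other hand, in the metric $\bar\metr$ the tori $x=\mathrm{const}$ have principal curvatures $\pm(1-m)/2$. By the Riccati equation, the curvature of $\bar\metr$ is then as large as we like when $m$ oscillates rapidly.
\end{remark}

\section{Proof of Theorem \ref{t:diam}}

Theorem \ref{t:local}$(ii)$ gives no bound on the derivatives of $\omega$ with respect to $g'$. We first show that $\omega$ can be smoothed without changing the isotopy class of its kernel.

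\begin{proposition}\label{p:heat}
There is a universal $\delta_1>0$ with the following property. For every sequence $(C_k)$ there is $s_0>0$ such that, if $M$ is closed and $g'$ satisfies $e^{-\delta_1}\bar\metr\le g'\le e^{\delta_1}\bar\metr$ and $|\nabla^k\mathrm{Rm}|\le C_k$, then the solution $\omega_s$ of the Hodge heat equation of $g'$ with $\omega_0=\omega$ satisfies
$$\omega_s\wedge d\omega_s\ge\tfrac12\,\mathrm{vol}_{g'},\qquad 0\le s\le s_0 .$$
\end{proposition}

\begin{proof}
Suppose the statement fails for $\delta_1=1/n$, for all large $n$. For each $n$ the inequality then fails at arbitrarily small positive times, with fixed curvature bounds. So we can choose counterexamples at points $q_n$ and times $s_n\to0$ such that the curvature of $g_n'/s_n$ tends to $0$ with all its derivatives.

Pull everything back to $\R^3$ by the exponential map of $g_n'/s_n$ at $q_n$. Then $g_n'/s_n$ tends to the Euclidean metric locally smoothly, and $\bar\metr_n/s_n$ does so locally uniformly. Put
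$$\alpha_n=s_n^{-1/2}\omega,\qquad \beta_n=s_n^{-1}d\omega .$$
With respect to $\bar\metr_n/s_n$ we have $|\alpha_n|=1$ and $\beta_n=*\alpha_n$. Moreover $d\beta_n=0$ and $d\alpha_n=s_n^{1/2}\beta_n\to0$.

Along a subsequence, $\alpha_n$ and $\beta_n$ converge weakly to $\alpha$ and $*\alpha$. The form $\alpha$ is bounded, closed and coclosed on $\R^3$, hence constant. By the div-curl lemma, the volume forms $\alpha_n\wedge\beta_n$ converge weakly to $\alpha\wedge*\alpha$. Thus $|\alpha|=1$.

The forms $s_n^{-1/2}\omega_{s_n\tau}$ and $s_n^{-1}d\omega_{s_n\tau}$ solve the Hodge heat equation of $g_n'/s_n$ in the time $\tau$. They are uniformly bounded for $\tau\le2$, by the Weitzenb\"ock formula and the maximum principle on $M_n$. By interior estimates they subconverge, smoothly for $\tau>0$, to bounded solutions of the Euclidean heat equation with initial data $\alpha$ and $*\alpha$. These solutions are constant. Taking $\tau=1$, the ratio of $\omega_{s_n}\wedge d\omega_{s_n}$ to $\mathrm{vol}_{g_n'}$ at $q_n$ tends to $1$, a contradiction.
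\end{proof}

Now let $M_n$ be any sequence of closed structures with $\Lambda\le1$ and $\diam(M_n)\le D$. Let $g_n'$ be given by Theorem \ref{t:local}$(ii)$ with $\delta=\delta_1$. These metrics have bounded diameter, because the distance of $\bar\metr$ does not exceed $d$. Put $\omega_n'=\omega_{s_0}$. By parabolic estimates, each covariant derivative of $\omega_n'$ is bounded uniformly in $n$. By Proposition \ref{p:heat},
\begin{equation}\label{eq:uniform}
\omega_n'\wedge d\omega_n'\ge\tfrac12\,\mathrm{vol}_{g_n'},
\end{equation}
and Gray's theorem shows that $\ker\omega_n'$ is isotopic to $\Delta_n$. After passing to a subsequence, one of two cases occurs.

\subsection{The volumes are bounded below}

By the Cheeger--Gromov compactness theorem, along a subsequence the $M_n$ can be identified with one manifold in such a way that the $g_n'$ converge smoothly. By Arzel\`a--Ascoli we may assume that the $\omega_n'$ converge in $C^1$. The limit is a contact form by \eqref{eq:uniform}. For large $n$ and $m$ the segment from $\omega_n'$ to $\omega_m'$ consists of contact forms. So $(M_n,\Delta_n)$ and $(M_m,\Delta_m)$ are contactomorphic. This proves $(ii)$.

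\subsection{The volumes tend to zero}

We use the structure theorem for collapse with bounded curvature and diameter \cite{fukaya}, \cite[\S\S1--4]{CFG}. Along a subsequence there are metrics $g_n''$ with $g_n''-g_n'\to0$ in $C^1$, and connected nilpotent groups $N_n$ of isometries of the universal cover of $(M_n,g_n'')$, such that:
\begin{itemize}
\item[-] $N_n$ is normalized by the deck transformations;
\item[-] its orbits on frames project to the fibers of a fibration of the oriented orthonormal frame bundle $P_n$ of $M_n$, and these fibers are compact, with diameters tending to $0$;
\item[-] the orbits in $M_n$ have positive dimension, and $N_n$ is transitive if the diameters of the $M_n$ tend to $0$.
\end{itemize}

A differential form on $M_n$ is an $SO(3)$-equivariant function on $P_n$. In these terms $d=\sum e^j\wedge E_j$, where $E_1,E_2,E_3$ are the standard horizontal fields. Both $SO(3)$ and the flows of the $E_j$ commute with lifted isometries. Hence they permute the fibers and preserve their normalized invariant measures. Averaging over the fibers therefore takes smooth forms to smooth $N_n$-invariant forms, and it commutes with $d$.

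Let $\omega_n''$ be the average of $\omega_n'$. The functions on $P_n$ that represent $\omega_n'$ and $d\omega_n'$ are uniformly Lipschitz, and the fibers shrink. So
$$\omega_n''-\omega_n'\to0,\qquad d\omega_n''-d\omega_n'\to0$$
uniformly. By \eqref{eq:uniform}, for large $n$ the segment from $\omega_n'$ to $\omega_n''$ consists of contact forms. Thus $\Delta_n$ is isotopic to $\ker\omega_n''$, and $(M_n,\Delta_n)$ has a nilpotent symmetry. Together with the first case, this excludes an infinite sequence of pairwise non-contactomorphic structures without nilpotent symmetry, and proves $(iii)$.

Finally, suppose that $(i)$ fails. After dilations we get counterexamples with $\Lambda\le1$ and $\diam(M_n)\to0$. Their volumes tend to $0$ by volume comparison for $g_n'$, so the preceding argument applies, with $N_n$ transitive. The isotropy group of the closure of $N_n$ is a compact subgroup of a connected nilpotent group. It is therefore central, and hence trivial, because the action is transitive and effective.

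So the universal cover of $M_n$ is the three dimensional nilpotent group $N_n$, and $\omega_n''$ lifts to a left-invariant contact form. This forces $N_n\simeq H_3$. The deck transformations preserve the left-invariant structure given by $g_n''$ on $\ker\omega_n''$, and all such structures on $H_3$ are isometric. Thus $(M_n,\Delta_n)$ is contactomorphic to a quotient of $H_3$ by isometries. This contradiction proves $(i)$. \qed

\end{document}
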